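\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,hyperref}

\title{On the probability of a large hole in the ground state of a Bose gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Ex}{\mathcal{D}}
\newcommand{\La}{\mathcal{L}}
\newcommand{\Nb}{\mathcal{N}}
\newcommand{\Pa}{\mathcal{P}}
\newcommand{\rb}{\bar\rho}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\,\mathrm{d}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\Div}{div}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Pb}[Thm]{Problem}

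\begin{document}
\maketitle

\begin{abstract}
Abanov predicted that the probability of finding a large region empty in the ground state of a quantum fluid is governed by the least action of a compressible flow in imaginary time. We prove this for the Lieb--Liniger gas at every coupling and density, and for bosons with a smooth nonnegative interaction of finite range in every dimension, away from phase coexistence. The result comes with a large deviation principle for the density at scale $R$, with speed $R^{d+1}$, in the thermodynamic limit. The proof estimates entropies by a kinetic action plus a Fisher information.
\end{abstract}

\section*{Introduction}

\paragraph{Motivations.} The square of the ground state of a Bose gas is a probability measure on configurations of points. The probability that a region of size $R$ contains no point is called the \emph{emptiness formation probability}, and it is one of the basic correlation functions in the theory of integrable systems \cite{KBI}. At positive temperature, deviations of the density have a cost proportional to the volume $R^d$ (see \cite{GLM} for rarefied gases). At zero temperature the cost is expected to be of order $R^{d+1}$, because in the path integral the hole takes a time of order $R$ to open and to close.

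Following \cite{AK}, Abanov \cite{Aba} predicted the constant in front of this power. It should be the least action needed to open the hole in a compressible fluid evolving in imaginary time, so that it depends on the interaction only through the equation of state. The prediction was formulated in dimension one, but it makes sense in any dimension. The variational problem was solved numerically for the Lieb--Liniger gas by Yeh and Kamenev \cite{YK}, and exactly for polytropic gases in \cite{YGK,AG}. These works take the hydrodynamic description as their starting point. Our purpose is to derive it from the many-body Hamiltonian.

\paragraph{Known results.} The constant has been obtained for some models whose ground state has an explicit description. These include impenetrable bosons on the line, that is, the sine process \cite{Wid}, the $\mathrm{Sine}_\beta$ processes \cite{VV}, and the XXZ chain at a special value of the anisotropy \cite{KMST}. For non-intersecting Brownian motions, the same kind of action was found by Matytsin \cite{Mat} and justified by Guionnet and Zeitouni \cite{GZ}.

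The closest result that does not use an exact solution is due to Crawford, Ng and Starr \cite{CNS}. For XXZ models on $\mathbb Z^d$, using reflection positivity, they prove upper and lower bounds of the form $\exp(-cR^{d+1})$, with different constants. To our knowledge, even the order of magnitude had not been established for the Lieb--Liniger gas at finite coupling, or for a continuous Bose gas with a short-range interaction in dimension $d\geq2$.

\paragraph{Statement of the problem.} Let $d\ge1$ and $\T_L:=\R^d/L\mathbb Z^d$. We consider
\[
H_N=-\frac12\sum_{i=1}^N\Delta_i+\sum_{i<j}v(x_i-x_j)\quad\text{on }L^2(\T_L^N),\qquad v=v_0+g\,\delta_0 .
\]
Here $v_0\in C^2(\R^d)$ is even, nonnegative and supported in $\{|x|<r_0\}$. The constant $g\geq0$ vanishes if $d\ge2$, and $v_0(0)+g>0$. The Lieb--Liniger gas is the case $d=1$, $v_0=0$. The lowest eigenvalue $E(N,L)$ is simple. Its normalized positive eigenfunction $\Psi$ is therefore symmetric and translation invariant. We study the measure $\mu:=\Psi^2\D x$.

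Let $E_D(n,\ell)$ be the ground state energy of $n$ particles in a cube of side $\ell$ with Dirichlet conditions. By the classical subadditivity argument (see \cite[Section~3.5]{Rue}), there is a continuous convex function $e$ on $[0,\infty)$ such that
\begin{equation}\label{eq.thermo}
\ell^{-d}E_D(n,\ell)\to e(\rho)\qquad\text{whenever }\ell\to\infty\text{ and }n/\ell^d\to\rho .
\end{equation}
The \emph{pressure} is $p(b):=\sup_{\rho\ge0}\{b\rho-e(\rho)\}$. We fix a density $\rb>0$. Lemma~\ref{lem.dilation} shows that $e$ is differentiable at $\rb$, and we set
\[
\lambda:=e'(\rb),\qquad F(\rho):=e(\rho)-e(\rb)-\lambda(\rho-\rb)=e(\rho)-\lambda\rho+p(\lambda)\geq0 .
\]
We assume that there is no phase coexistence at this density:
\begin{equation}\label{eq.pure}
F(\rho)>0\quad\text{for all }\rho\ne\rb .
\end{equation}
Equivalently, $p$ is differentiable at $\lambda$. This excludes at most countably many chemical potentials. For the Lieb--Liniger gas it excludes none: $e$ is analytic on $(0,\infty)$ \cite{LL} and superlinear, hence strictly convex.

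Let $\mathcal M$ be the set of nonnegative Radon measures on $\R^d$ with the vague topology, and let $\mathcal T:=C_c^\infty([0,\infty)\times\R^d)$.

\begin{Def}
A \emph{path} starting from $m\in\mathcal M$ is a pair $(\rho,j)\in L^1_{\rm loc}([0,\infty)\times\R^d;\R_+\times\R^d)$ such that
\[
\int_0^\infty\!\!\int(\rho\,\partial_t\varphi+j\cdot\nabla\varphi)\D x\D t+\int\varphi(0,\cdot)\D m=0\qquad\text{for all }\varphi\in\mathcal T .
\]
It is \emph{regular} if it is smooth, $\rho>0$, and $(\rho-\rb,j)$ has compact support. With the convention $0/0=0$, its action is
\[
\A(\rho,j):=\int_0^\infty\!\!\int\Big\{\frac{|j|^2}{2\rho}+F(\rho)\Big\}\D x\D t .
\]
\end{Def}

\begin{Pb}\label{pb}
Given $m\in\mathcal M$, minimize $2\A$ among the paths starting from $m$. We call $I(m)$ the infimum. For an open set $\Omega$, we set
\[
S(\Omega):=\inf\{I(m):m(\Omega)=0\}.
\]
\end{Pb}

The factor $2$ accounts for negative times. When $\Omega$ is an interval, $S(\Omega)$ is the action of Abanov's instanton.

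\paragraph{Statement of the main result.} Limits are taken along an arbitrary sequence of parameters $(N,L,R)$ such that
\begin{equation}\label{eq.regime}
R\to\infty,\qquad L/R\to\infty,\qquad N/L^d\to\rb .
\end{equation}
There is no upper bound on $L$, so the results also hold if the thermodynamic limit is taken first.

\begin{Thm}\label{thm.hole}
Assume \eqref{eq.pure}. Let $\Omega\subset\R^d$ be a nonempty bounded open set such that $\overline\Omega\subset s\Omega$ for all $s>1$, for instance a convex one containing the origin. Then $0<S(\Omega)<\infty$ and
\[
\lim\frac1{R^{d+1}}\log\mu\big(\text{no particle lies in }R\Omega\big)=-S(\Omega).
\]
\end{Thm}

Neither the density nor the interaction is assumed to be small. Hard cores, long-range interactions and densities of phase coexistence are not covered.

\paragraph{The large deviation formulation.} We identify $\T_L$ with $[-L/2,L/2)^d$ and define the rescaled density $\pi:=R^{-d}\sum_i\delta_{x_i/R}\in\mathcal M$.

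\begin{Thm}\label{thm.ldp}
Assume \eqref{eq.pure}. The function $I$ is convex, has compact sublevel sets, and vanishes only at $\rb\D x$. For every Borel set $G\subset\mathcal M$,
\[
-\inf_{\operatorname{int}G}I\le\liminf\frac{\log\mu(\pi\in G)}{R^{d+1}}\le\limsup\frac{\log\mu(\pi\in G)}{R^{d+1}}\le-\inf_{\overline G}I .
\]
\end{Thm}

The method comes from Baradat's construction of the pressure in the Br\"odinger problem \cite{Bar}. A law on paths with finite entropy is hard to deform. He therefore works with curves of densities, for which the entropy becomes a kinetic action plus a Fisher information. He splits the fluid into phases, builds competitors by transporting the phases, and obtains a multiplier from the resulting bound on the optimal value.

In our setting, the Fisher information of an $N$-particle density is its quantum kinetic energy. An action plus an excess of quantum energy then bounds the entropy with respect to the unknown measure $\mu$ (Lemma~\ref{lem.entropy}). We get the lower bound by splitting $\mu$ into phases and transporting them, without ever estimating $\Psi$ pointwise. Transport also bounds the optimal energy at neighbouring densities (Lemma~\ref{lem.dilation}), and this yields the multiplier that makes the two bounds match.

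Three other ingredients are classical: the IMS localization formula \cite{CFKS}, Agmon's identity \cite{Agm}, and convex duality for dynamical transport problems (see for instance \cite{OPS}). The main constraint is that every error has to be $o(R^{d+1})$ however large the torus is.

\paragraph{Outline of the paper.} Section~\ref{sec.prelim} collects the estimates on the energy. Section~\ref{sec.dual} identifies the dual of Problem~\ref{pb}. The upper and lower bounds are proved in Sections~\ref{sec.upper} and~\ref{sec.lower}, and the two theorems in Section~\ref{sec.concl}. In Section~\ref{sec.small} we recover Feynman's structure factor from the rate function.

\section{Notations and preliminary results}\label{sec.prelim}

\subsection{Energy, Fisher information and entropy}

A \emph{state} is a probability density $\nu$ for finitely many labelled particles, in $\T_L$ or in $\R^d$, with $\sqrt\nu\in H^1$. Its energy is
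\[
\En(\nu):=\frac12\int|\nabla\sqrt\nu|^2+\sum_{i<j}\E_\nu\,v(x_i-x_j),
\]
where $\E_\nu\,\delta_0(x_i-x_j)$ is the value at $0$ of the continuous density of $x_i-x_j$. We call the first term the Fisher term. The ground state energies are the minima of $\En$, with no symmetry constraint.

The functional $\En$ is convex. If the particles are divided into groups, then $\En(\nu)$ is at least the sum of the energies of the marginals of the groups, because $v\geq 0$ and the Fisher term is superadditive.

For fixed $N$ and $L$, the function $\log\Psi$ is Lipschitz. If $g=0$, this follows from elliptic regularity and Harnack's inequality. If $g>0$, let $q$ be the even periodic function with $q''=2\delta_0-2/L$ and $q(0)=0$. Then $\Psi\exp(-\frac g2\sum_{i<j}q(x_i-x_j))$ solves an elliptic equation with bounded coefficients, and the same argument applies to it. The ground state representation thus holds for all states on $\T_L^N$:
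\begin{equation}\label{eq.gsr}
\Ex(\nu):=\En(\nu)-E(N,L)=\frac18\int\Big|\nabla\log\frac\nu\mu\Big|^2\D\nu .
\end{equation}
We write $H(\cdot|\cdot)$ for the relative entropy.

\begin{Lem}\label{lem.entropy}
Let $(Z_s)_{0\le s\le\Theta}$ be a process in $\T_L^N$ with absolutely continuous trajectories, whose laws $\nu_s$ are states. If $\nu_0=\mu$, then
\begin{equation}\label{eq.cost}
H(\nu_\Theta|\mu)\le\int_0^\Theta\Big\{\E|\dot Z_s|^2+2\Ex(\nu_s)\Big\}\D s .
\end{equation}
\end{Lem}

\begin{proof}
We may assume that the right-hand side is finite. The curve $\nu_s$ solves the continuity equation with velocity $\E[\dot Z_s|Z_s]$. Convolve this equation, and $\mu$, with the heat kernel at time $\eta$. We obtain positive smooth densities $\nu^\eta_s$, $\mu^\eta$, and a velocity $c^\eta_s$ with $\int|c_s^\eta|^2\D\nu_s^\eta\le\E|\dot Z_s|^2$ by Jensen's inequality. Hence
\[
\frac{\mathrm d}{\mathrm ds}H(\nu_s^\eta|\mu^\eta)=\int c_s^\eta\cdot\nabla\log\frac{\nu_s^\eta}{\mu^\eta}\D\nu_s^\eta
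\le\E|\dot Z_s|^2+\int\Big|\nabla\sqrt{\nu_s^\eta}-\frac12\sqrt{\nu_s^\eta}\,\nabla\log\mu^\eta\Big|^2 .
\]
Convolution decreases the Fisher term, so $\sqrt{\nu^\eta_s}\to\sqrt{\nu_s}$ in $H^1$ as $\eta\to0$, with norms bounded by that of the limit. Moreover $\nabla\log\mu^\eta\to\nabla\log\mu$ boundedly and almost everywhere. We integrate in $s$ and conclude by dominated convergence, \eqref{eq.gsr}, and the lower semicontinuity of the entropy.
\end{proof}

\subsection{The equation of state}

For a configuration $x$, let $\Pa_r(x)$ be the number of couples $(i,j)$, including $i=j$, such that $|x_i-x_j|\le r$. We write $\Pa:=\Pa_1$. The quantity $\Pa_r$ is comparable to the sum of the squared occupation numbers in a tiling by cubes of side comparable to $r$. Therefore
\begin{equation}\label{eq.pairs}
\Pa_r\le C(r/r')^d\,\Pa_{r'}\quad(r'\le r),\qquad\Pa(x\cup y)\le C\big(\Pa(x)+\Pa(y)\big).
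\end{equation}

\begin{Lem}\label{lem.superstable}
Every state $\nu$ with $n$ particles satisfies $\E_\nu\Pa\le C(\En(\nu)+n)$.
\end{Lem}

\begin{proof}
If $v_0(0)>0$, this follows from \eqref{eq.pairs} with $r'$ small. Otherwise $d=1$ and $g>0$. Tile the space by intervals of length between $1$ and $2$, and split the integrals according to the interval containing each particle. It is enough to show that the Neumann energy of $k$ particles in one interval is at least $k^2/C$ when $k$ is large.

Divide the interval into $\lceil\sqrt k\rceil$ equal parts and split the integrals again. At least $k/2$ particles share their part $J$ with $k'\ge\sqrt k/4$ others, located at $y_1,\dots,y_{k'}$. In the variable of such a particle, we use
\[
\int_J|\psi|^2\le\frac{2|J|}{k'}\sum_{l}|\psi(y_l)|^2+2|J|^2\int_J|\psi'|^2\le\frac Ck\Big(\sum_l|\psi(y_l)|^2+\int_J|\psi'|^2\Big).
\]
Summing over these particles gives the claim.
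\end{proof}

In particular $E_D(n,\ell)\ge n^2/(C\ell^d)-n$ for $\ell\geq1$. Together with \eqref{eq.thermo}, this shows that $p$ is finite, that
\begin{equation}\label{eq.pressure}
\ell^{-d}\max_n\{bn-E_D(n,\ell)\}\to p(b)\qquad(\ell\to\infty),
\end{equation}
and that $\rho^2+e(\rho)\le C(1+F(\rho))$.

\begin{Lem}\label{lem.dilation}
The function $e$ is differentiable at $\rb$, and $F(\rho)\le C(\rho-\rb)^2$ near $\rb$.
\end{Lem}

\begin{proof}
Push the Dirichlet ground state of $n=\lfloor\rb\ell^d\rfloor$ particles forward by the dilation of ratio $1+h$, where $|h|\le1/2$. The Fisher term is multiplied by $(1+h)^{-2}$ and the contact term by $(1+h)^{-1}$. Moreover,
\[
|v_0((1+h)x)-v_0(x)-h\,x\cdot\nabla v_0(x)|\le Ch^2\,\mathbf 1_{|x|\le2r_0}.
\]
By Lemma~\ref{lem.superstable}, $E_D(n,(1+h)\ell)\le E_D(n,\ell)+\ell^d(s_\ell h+Ch^2)$, where $s_\ell$ is bounded and independent of $h$. Along a subsequence, $s_\ell\to s$ and we get
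\[
(1+h)^d\,e\big(\rb(1+h)^{-d}\big)\le e(\rb)+sh+Ch^2 .
\]
Thus the convex function $e$ is touched from above at $\rb$ by a smooth function. Both assertions follow.
\end{proof}

\subsection{Splitting a state into phases}

Consider a grid of cubic \emph{cells} of large side $\ell$, and set $\ell_+:=\ell+\sqrt\ell$. Choose smooth functions $\chi_\alpha\geq0$, indexed by the cells and translates of each other, such that $\sum_\alpha\chi_\alpha^2=1$ on $\R^d$ and $|\nabla\chi_\alpha|^2\le C/\ell$. We take $\chi_\alpha$ supported in the cube of side $\ell_+$ concentric with $\alpha$.

A \emph{box} is a cube $\Lambda$ made of cells, of side at most $L-2\ell$. We call $\Lambda^+$ and $\Lambda^-$ the concentric cubes whose sides are larger by $\sqrt\ell$ and smaller by $\sqrt\ell+2r_0$ respectively. Let $\chi_*:=(1-\sum_{\alpha\subset\Lambda}\chi_\alpha^2)^{1/2}$, which also satisfies $|\nabla\chi_*|^2\le C/\ell$.

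A \emph{labelling} $\omega$ gives each particle a label, which is either a cell of $\Lambda$ (an \emph{inner} particle) or $*$ (an \emph{outer} particle). We call $n_\alpha$ the number of particles with label $\alpha$. Every state is a mixture of \emph{phases} $\nu_\omega$, which are states, with weights $w_\omega$:
\[
\nu=\sum_\omega w_\omega\nu_\omega,\qquad w_\omega\nu_\omega:=\nu\prod_i\chi_{\omega_i}^2(x_i).
\]
Let $\Nb(A)$ be the number of particles in $A$, and let $\nu_\omega^\out$ be the marginal of the outer particles. The IMS formula and superadditivity give
\begin{gather}
\sum_\omega w_\omega\En(\nu_\omega)\le\En(\nu)+\frac C\ell\,\E_\nu\Nb(\Lambda^+),\label{eq.ims}\\
\En(\nu_\omega)\ge\En(\nu_\omega^\out)+\sum_{\alpha\subset\Lambda}E_D(n_\alpha,\ell_+).\label{eq.split}
\end{gather}
The outer particles do not interact with particles placed in $\Lambda^-$.

For a ground state on the torus, the law of $n_\alpha$ under the weights $w_\omega$ depends neither on $\alpha$ nor on the box, by translation invariance.

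\begin{Lem}\label{lem.lln}
Let $\ell\to\infty$, $L/\ell\to\infty$ and $N/L^d\to\rb$. For the phases of $\mu$, we have $n_\alpha/\ell^d\to\rb$ in probability. Moreover, uniformly in $N'\le2N$,
\begin{equation}\label{eq.far}
E(N',L)-\lambda N'\ge E(N,L)-\lambda N-o(L^d).
\end{equation}
\end{Lem}

\begin{proof}
Split the ground state of $N'$ particles with a box of $(1-o(1))(L/\ell)^d$ cells. The mean of $n_\alpha$ is $N'\ell^d/L^d$. Set
\[
W:=\ell^{-d}\big(E_D(n_\alpha,\ell_+)-\lambda n_\alpha\big)+p(\lambda).
\]
By \eqref{eq.pressure}, $W\ge-o(1)$ uniformly. By \eqref{eq.ims} and \eqref{eq.split},
\[
\E W\le L^{-d}\big(E(N',L)-\lambda N'\big)+p(\lambda)+o(1).
\]
For $N'=N$, the right-hand side is at most $o(1)$, since $E(N,L)\le E_D(N,L-r_0)$. This proves \eqref{eq.far}, and shows that $W\to0$ in probability when $N'=N$. Finally, let $\theta>0$. By \eqref{eq.thermo}, \eqref{eq.pure} and the quadratic lower bound on $E_D$, the variable $W$ is eventually bounded below by a positive constant on $\{|n_\alpha/\ell^d-\rb|\ge\theta\}$.
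\end{proof}

\section{The variational problem and its dual}\label{sec.dual}

For $\varphi\in\mathcal T$, we define
\[
\B(\varphi):=\int_0^\infty\!\!\int\Big\{p\Big(\lambda-\partial_t\varphi+\frac12|\nabla\varphi|^2\Big)-p(\lambda)\Big\}\D x\D t .
\]
The upper bound will involve compactly supported test functions, and the lower bound will involve regular paths. The following proposition shows that nothing is lost at infinity.

\begin{Prop}\label{prop.dual}
For all $m\in\mathcal M$,
\begin{equation}\label{eq.dual}
I(m)=2\sup_{\varphi\in\mathcal T}\Big\{\int\varphi(0,\cdot)\D m-\B(\varphi)\Big\}.
\end{equation}
If $I(m)<\infty$, there are regular paths $(\rho^n,j^n)$ such that $\rho^n(0,\cdot)\to m$ in $\mathcal M$ and $2\A(\rho^n,j^n)\to I(m)$.
\end{Prop}

\begin{proof}
Call $I_*$ the right-hand side of \eqref{eq.dual}. The infimum of $2\A$ over regular paths is a convex function of the starting point. Let $\bar I$ be its lower semicontinuous envelope. As $\mathcal M$ is metrizable, it suffices to prove $I_*\le I\le\bar I\le I_*$.

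\paragraph{Step 1: The first two inequalities.} For any path starting from $m$ and any $\varphi\in\mathcal T$, the continuity equation and the definition of $p$ give
\[
\int\varphi(0,\cdot)\D m\le\iint\Big\{\frac{|j|^2}{2\rho}+\rho\Big(\frac12|\nabla\varphi|^2-\partial_t\varphi\Big)\Big\}\le\A(\rho,j)+\B(\varphi).
\]
Hence $I_*\le I$. Along a sequence of paths of bounded action, $\rho$ is bounded in $L^2_{\rm loc}$ and $j$ in $L^{4/3}_{\rm loc}$. If the starting points converge to $m$, any weak limit is a path starting from $m$. Since $\A$ is weakly lower semicontinuous, $I\le\bar I$.

By the Fenchel--Moreau theorem,
\[
\bar I(m)=\sup_{f\in C_c(\R^d)}\Big\{\int f\D(m-\rb)-\Gamma(f)\Big\},\qquad
\Gamma(f):=\sup_{(\rho,j)\text{ regular}}\Big\{\int f\,(\rho(0,\cdot)-\rb)-2\A(\rho,j)\Big\}\ge0 .
\]
We fix $f$ with $\Gamma(f)<\infty$. It remains to prove that $I_*(m)\ge\int f\D(m-\rb)-\Gamma(f)$.

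\paragraph{Step 2: Existence of a multiplier.} We work on $\R^{1+d}$ and write $D=(\partial_t,\nabla)$. For $r>-\rb$, let $\La(r,j):=\frac{|j|^2}{2(\rb+r)}+F(\rb+r)$. The Legendre transform of $\La$ is
\[
\La^*(a,b)=p\big(\lambda+a+|b|^2/2\big)-p(\lambda)-\rb a .
\]
It is finite, convex, nonnegative, even in $b$, and zero at the origin. Also,
\begin{equation}\label{eq.BL}
\B(\varphi)=\rb\int\varphi(0,\cdot)+\int_0^\infty\!\!\int\La^*(-D\varphi).
\end{equation}

For a field $U=(r,j)$ in $\mathcal X:=(L^2\cap C_0)(\R^{1+d};\R^{1+d})$, set $\mathcal J(U):=\iint\La(U)$ if $r>-\rb$ everywhere, and $\mathcal J(U):=\infty$ otherwise. This functional is convex. By Lemma~\ref{lem.dilation}, it is bounded on a neighbourhood of $0$.

Let $\mathcal V\subset\mathcal X$ be the space of smooth compactly supported fields with $\partial_tr+\Div j=0$. A field in $\mathcal V$ with $\mathcal J(U)<\infty$ gives two regular paths with the same starting point, one for $t\geq0$ and one by time reversal. Thus
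\[
\int f\,r(0,\cdot)\le\mathcal J(U)+\Gamma(f)\qquad\text{for all }U\in\mathcal V.
\]
By the Hahn--Banach theorem, the left-hand side extends to a continuous linear form $\Xi$ on $\mathcal X$ with $\Xi\le\mathcal J+\Gamma(f)$.

Let $k(t,x)=\kappa(t)\varrho(x)$ be a product of even mollifiers, with $\kappa$ supported in $[-\sigma,\sigma]$. Set $\Xi_k:=\Xi*k$ and $\tilde f:=f*\varrho$. Convolution with $k$, or with any of its derivatives, maps $L^2$ continuously into $\mathcal X$. So $\Xi_k$ and all its derivatives are in $L^2$. By Jensen's inequality, $\Xi_k\le\mathcal J+\Gamma(f)$. We take the supremum over $U$, gluing pointwise almost-maximizers with a partition of unity, and obtain
\[
\iint\La^*(\Xi_k)\le\Gamma(f).
\]
The field $\Xi_k-(\kappa\tilde f,0)$ is orthogonal to $\mathcal V$. Hence $\Xi_k=(\kappa\tilde f,0)+D\psi$, where $\psi$ is smooth and $D\psi\in L^2\cap L^\infty$.

\paragraph{Step 3: Truncation.} Let $\eps>0$. There are a ball $B$ containing the support $K$ of $\kappa\tilde f$ and a constant $c$ such that $|\psi-c|<\eps$ on $\partial B$. Indeed, if $d\ge2$, Sobolev's inequality and the Lipschitz bound show that $\psi$ has a limit at infinity. If $d=1$, we use
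\[
\int_1^\infty\big(\operatorname{osc}_{\partial B_s}\psi\big)^2\frac{\mathrm ds}s\le2\pi\iint|D\psi|^2<\infty .
\]
Let $\vartheta$ be smooth, zero on $[-\eps,\eps]$, with $0\le\vartheta'\le1$ and $\vartheta'=1$ outside $[-2\eps,2\eps]$. Then $\psi_\eps:=\vartheta(\psi-c)\mathbf 1_B$ is smooth and compactly supported. Set $\Xi^\eps:=(\kappa\tilde f,0)+D\psi_\eps$.

Outside $K$, we have $\La^*(\Xi^\eps)\le\La^*(\Xi_k)$, because $\La^*$ is convex and minimal at $0$. On $K$, the two integrals differ by at most
\[
C\int_{K\cap\{|\psi-c|\le2\eps\}}|D\psi| .
\]
This tends to $0$ with $\eps$, uniformly in $c$, because the image by $\psi$ of the finite measure $\mathbf 1_K|D\psi|\D t\D x$ has no atom. We choose $\eps$ so that $\iint\La^*(\Xi^\eps)\le\Gamma(f)+\sigma$.

\paragraph{Step 4: Conclusion.} Let $\eta\in(0,1)$, $\beta(t):=\int_{-\infty}^t\kappa-\mathbf 1_{t>0}$ and $\phi:=(1-\eta)(\psi_\eps+\beta\tilde f)$. For $t\ne0$,
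\[
D\phi=(1-\eta)\big(\Xi^\eps+(0,\beta\nabla\tilde f)\big).
\]
Since $|\beta|\le\mathbf 1_{[-\sigma,\sigma]}$, convexity gives $\iint_{t\neq0}\La^*(D\phi)\le\Gamma(f)+C(\eta,\tilde f)\,\sigma$.

For $t>0$, define $\varphi(t,x):=\frac12(\phi(-t,x)-\phi(t,x))$. This function extends to an element of $\mathcal T$ with $2\varphi(0,\cdot)=(1-\eta)\tilde f$. As $\La^*$ is convex and even in $b$,
\[
2\int_0^\infty\!\!\int\La^*(-D\varphi)\le\iint_{t\neq 0}\La^*(D\phi).
\]
By \eqref{eq.BL}, we obtain
\[
I_*(m)\ge(1-\eta)\int\tilde f\D(m-\rb)-\Gamma(f)-C(\eta,\tilde f)\,\sigma .
\]
We let $\sigma\to0$, and then $\eta\to0$ and $\varrho\to\delta_0$.
\end{proof}

\section{The upper bound}\label{sec.upper}

\subsection{Statement of the result}

\begin{Prop}\label{prop.upper}
For all $\varphi\in\mathcal T$,
\[
\limsup\frac1{R^{d+1}}\log\E_\mu\exp\Big(2R^{d+1}\int\varphi(0,\cdot)\D\pi\Big)\le2\B(\varphi).
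\]
\end{Prop}

The proof needs two lemmas. The first one says that $\lambda$ is the cost of a particle even when the number of added particles is much smaller than $N$.

\begin{Lem}\label{lem.chem}
For every $\eps>0$ there is $C_\eps$ such that, far enough along the sequence \eqref{eq.regime} and for all $N'\le2N$,
\[
E(N',L)\ge E(N,L)+\lambda(N'-N)-\eps|N'-N|-C_\eps .
\]
\end{Lem}

It leads to the second one, a local density approximation whose error does not depend on the size of the torus.

\begin{Lem}\label{lem.lda}
For $a\in C_c(\R^d)$, let $G(a):=\sup_\nu\{\E_\nu\sum_ia(x_i/R)-\Ex(\nu)\}$, where $\nu$ runs over the states on $\T_L^N$. Then
\[
\limsup R^{-d}G(a)\le\int\{p(\lambda+a(x))-p(\lambda)\}\D x .
\]
\end{Lem}

\subsection{Proof of Proposition \ref{prop.upper} using Lemma \ref{lem.lda}}

Let $\Phi_t:=R\sum_i\varphi(t,x_i/R)$, and let $\nu_t$ be the state proportional to $e^{2\Phi_t}\mu$. Formula \eqref{eq.gsr} gives Agmon's identity
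\[
\Ex(\nu_t)=\frac12\,\E_{\nu_t}\sum_i|\nabla\varphi(t,x_i/R)|^2 .
\]
With $a_t:=(-\partial_t\varphi+\frac12|\nabla\varphi|^2)(t,\cdot)$, we deduce
\[
-\frac{\mathrm d}{\mathrm dt}\log\E_\mu e^{2\Phi_t}=2R\Big(\E_{\nu_t}\sum_ia_t(x_i/R)-\Ex(\nu_t)\Big)\le2R\,G(a_t).
\]
We integrate from $0$ to a time after which $\varphi$ vanishes. All the $a_t$ lie below a single function of $C_c(\R^d)$, and $G$ is monotone. So Lemma~\ref{lem.lda} and the reverse Fatou lemma give the result. \qed

\subsection{Proof of Lemma \ref{lem.chem}}

We will use two rough bounds. Removing particles from a state does not increase its energy. Adding $k$ independent uniform particles increases it by at most $Ck$, as long as the total density stays bounded.

Fix a small $\theta>0$. Let $\ell\to\infty$, $L/\ell\to\infty$, $M/L^d\to\rb$, and $k:=\lfloor\theta\ell^d\rfloor$. Split the ground state of $M$ particles with a box $\Lambda$ made of one cell, and let $n$ be the number of inner particles.

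In a phase with $|n/\ell^d-\rb|\le\theta$, replace the inner particles by an independent Dirichlet ground state of $n\pm k$ particles in $\Lambda^-$. By \eqref{eq.split}, \eqref{eq.thermo} and Lemma~\ref{lem.dilation}, the energy changes by at most
\[
\ell^d\big\{e(n/\ell^d\pm\theta)-e(n/\ell^d)+o(1)\big\}\le\pm\lambda k+(C\theta^2+o(1))\ell^d .
\]
The other phases have total weight $o(1)$ by Lemma~\ref{lem.lln}, and we use the rough bounds for them. Averaging with \eqref{eq.ims},
\[
E(M\pm k,L)\le E(M,L)\pm\lambda k+(C\theta+o(1))k .
\]
This holds along every such sequence. We can therefore fix $\theta$, and then $k\geq1$, $\eta>0$ and $L_0$, such that
\[
E(M\pm k,L)\le E(M,L)\pm\lambda k+\eps k\qquad\text{if }L\ge L_0\text{ and }|M/L^d-\rb|\le2\eta .
\]
If $|N'-N|\le\eta L^d$, we go from $N'$ to $N$ by steps of size $k$, and use the rough bounds for the remainder. If $|N'-N|>\eta L^d$, the claim follows from \eqref{eq.far}. \qed

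\subsection{Proof of Lemma \ref{lem.lda}}

Let $Q$ be a cube centred at $0$ such that $a$ is supported in $\frac12Q$. Divide it into cubes of side $\delta$, and split an arbitrary state $\nu$ with the box $\Lambda=RQ$ and $\ell=\delta R$.

In a phase with $n$ inner particles, replace these by a Dirichlet ground state of $n':=\lfloor\rb|Q|R^d\rfloor$ particles in $\Lambda^-$. This gives
\[
E(N-n+n',L)\le\En(\nu_\omega^\out)+R^d|Q|\,e(\rb)+o(R^d).
\]
Together with Lemma~\ref{lem.chem} and \eqref{eq.split}, we get
\[
\Ex(\nu_\omega)\ge\sum_\alpha\big\{E_D(n_\alpha,\ell_+)-(\lambda+\eps)n_\alpha\big\}+R^d|Q|\big(p(\lambda)-\eps\rb\big)-o(R^d).
\]
Fix real numbers $b_\alpha$. We apply \eqref{eq.pressure} at $\lambda+\eps+b_\alpha$ and average with \eqref{eq.ims}. As $\eps$ is arbitrary, we obtain, uniformly in $\nu$,
\begin{equation}\label{eq.lda}
\E_\nu\sum_{i,\alpha}b_\alpha\chi_\alpha^2(x_i)\le\Ex(\nu)+\frac C\ell\,\E_\nu\Nb(2RQ)+R^d\sum_\alpha\delta^d\{p(\lambda+b_\alpha)-p(\lambda)\}+o(R^d).
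\end{equation}

To control the localization error, let
\[
\gamma:=\sup_\nu\big\{\E_\nu\Nb(\tfrac12RQ)-\Ex(\nu)\big\}\in[0,N].
\]
By translation invariance, $\E_\nu\Nb(2RQ)\le4^d(\Ex(\nu)+\gamma)$. Apply \eqref{eq.lda} with a single cell and $b=2$. For large $R$, this yields
\[
2\,\E_\nu\Nb(\tfrac12RQ)\le2\Ex(\nu)+\gamma+CR^d .
\]
Taking the supremum over $\nu$ gives $2\gamma\le\gamma+CR^d$, so $\gamma\le CR^d$.

Now let $\delta$ and $\eta$ be small and fixed. By the previous bound, the localization error in \eqref{eq.lda} is at most $\eta\Ex(\nu)+o(R^d)$. Take for $b_\alpha$ the maximum of $(1+\eta)a(\cdot/R)$ on the cube of side $2\ell$ concentric with $\alpha$. Then $\sum_\alpha b_\alpha\chi_\alpha^2\ge(1+\eta)a(\cdot/R)$, and so
\[
(1+\eta)\limsup R^{-d}G(a)\le\sum_\alpha\delta^d\{p(\lambda+b_\alpha)-p(\lambda)\}.
\]
We conclude by letting $\delta\to0$ and $\eta\to0$. \qed

\section{The lower bound}\label{sec.lower}

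\begin{Prop}\label{prop.lower}
Let $(\rho,j)$ be a regular path starting from $m$.
\begin{enumerate}[label=(\alph*)]
\item For every neighbourhood $O$ of $m$ in $\mathcal M$,
\[
\liminf R^{-d-1}\log\mu(\pi\in O)\ge-2\A(\rho,j).
\]
\item If $\Omega$ and $\Omega'$ are bounded open sets with $\overline\Omega\subset\Omega'$, then
\[
\liminf R^{-d-1}\log\mu\big(\pi(\Omega)=0\big)\ge-2\A(\rho,j)-C'\Big(m(\Omega')\Big(1+\int F(m)\Big)\Big)^{1/2},
\]
where $C'$ depends only on $d$, $v$, $\rb$ and $\Omega'$.
\end{enumerate}
\end{Prop}

\begin{proof}
We build a process starting from $\mu$ and estimate its \emph{cost}, by which we mean the right-hand side of \eqref{eq.cost}. The process is defined phase by phase, on a common time interval. By convexity of $\Ex$, its cost is at most the average of the costs of the phases.

\paragraph{Step 1: Phases and guiding trajectories.} After reversing time, we have a smooth solution $(\rho_t,j_t)_{0\le t\le T}$ of the continuity equation with $\rho_0=\rb$, $\rho_T=m$ and the same action. Let $\phi_{t',t}$ be the flow of $u:=j/\rho$ between the times $t'$ and $t$.

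We may assume that $O$ is defined by finitely many functions of $C_c(\R^d)$. Choose a cube $Q$ centred at $0$ such that $\frac12Q$ contains their supports and those of $u_t$ and $\rho_t-\rb$. Let $\tau=T/k_0$ be small and $t_k:=k\tau$. Divide $Q$ into cubes $Q_\alpha$ of side $\delta\le\tau^2$, with centres $z_\alpha$. Below, $C$ may depend on the path and on $Q$, but not on $\tau$ or $\delta$. The terms $o(1)$ refer to \eqref{eq.regime}, with $\tau$ and $\delta$ fixed.

Split $\mu$ with the box $RQ$ and $\ell=\delta R$. By \eqref{eq.ims} and translation invariance,
\begin{equation}\label{eq.background}
\sum_\omega w_\omega\Ex(\mu_\omega)\le CR^d/\ell=o(R^d).
\end{equation}
Call a labelling \emph{good} if $|n_\alpha/\ell^d-\rb|\le\eps_R$ for all $\alpha$. By Lemma~\ref{lem.lln}, we can choose $\eps_R\to0$ so that the total weight of the good labellings tends to $1$. In the other phases, nothing moves. In a good phase, the outer particles stay at their initial positions $X^\out$.

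Fix a good labelling. To the particles with label $\alpha$, assign the first $n_\alpha$ terms of a fixed equidistributed sequence in $Q_\alpha$. Call $y_i$ the point assigned to particle $i$, and set $y_i(t):=\phi_{0,t}(y_i)$. These trajectories are deterministic. The measure $R^{-d}\sum_i\delta_{y_i(t)}$ converges weakly to $\rho_t\mathbf 1_Q$, uniformly over the good labellings.

\paragraph{Step 2: Rigid motions.} For $0\le k\le k_0$, group the inner particles according to the cube $Q_\alpha$ that contains $y_i(t_k)$. The group $\alpha$ has
\[
n_\alpha^k=R^d\Big(\int_{Q_\alpha}\rho_{t_k}+o(1)\Big)
\]
particles. Choose $C_1\geq1$ such that $\phi_{t_k,t}-\mathrm{Id}$ is $C_1\tau$-Lipschitz for the maximum norm when $t\in[t_k,t_{k+1}]$.

Let $Y^k$ be a random configuration of the inner particles in which the group $\alpha$ follows the Dirichlet ground state of the cube of centre $Rz_\alpha$ and side $(1-2C_1\tau)\ell$. All these groups are independent of each other and of the initial configuration.

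For $k<k_0$, the $k$-th rigid motion starts from $Y^k$ and lasts for a time $\tau R$. After a time $R(t-t_k)$, the group $\alpha$ has been translated by $R(\phi_{t_k,t}(z_\alpha)-z_\alpha)$. The cubes stay at mutual distance at least $C_1\tau\ell$, and at distance at least $C_1\tau\ell$ from the boundary of $RQ$. So for large $R$ the groups interact neither with each other nor with the outer particles. The energy of the law $\nu_{\omega,t}$ of the configuration is thus
\[
\En(\nu_{\omega,t})=\En(\mu_\omega^\out)+\sum_\alpha E_D\big(n_\alpha^k,(1-2C_1\tau)\ell\big).
\]
By \eqref{eq.split}, we have $\En(\mu_\omega^\out)\le\En(\mu_\omega)-R^d(|Q|e(\rb)+o(1))$. The function $e$ is locally Lipschitz on $(0,\infty)$, and $\int_Q(\rho_t-\rb)=0$. It follows that
\begin{equation}\label{eq.rigid}
\Ex(\nu_{\omega,t})\le\Ex(\mu_\omega)+R^d\Big(\int F(\rho_t)+C\tau+o(1)\Big).
\end{equation}
The same bound, with $t=T$, holds for the law of $(Y^{k_0},X^\out)$. The sum of the squared velocities is
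\[
\sum_\alpha n^k_\alpha\,\big|u\big(t,\phi_{t_k,t}(z_\alpha)\big)\big|^2\le R^d\Big(\int\rho_t|u_t|^2+C\tau+o(1)\Big).
\]
Apart from the term $\Ex(\mu_\omega)$, the rigid motions therefore cost at most $R^{d+1}(2\A(\rho,j)+C\tau+o(1))$ in total.

\paragraph{Step 3: Junctions.} For each $0\le k\le k_0$, we must move the inner particles from $X$ to $X':=Y^k$. Here $X$ is the initial configuration if $k=0$, and the end of the previous rigid motion otherwise. The configuration $X'$ is independent of $(X,X^\out)$. Both $X_i$ and $X_i'$ are within $C\ell$ of $Ry_i(t_k)$.

Let $U_i$ be independent random vectors, independent of everything else. We give them a fixed smooth density supported in the unit ball, whose square root is in $H^1$. Let $b(s):=s^{2/3}$ on $[0,1]$ and $b(s):=s$ on $[1,\ell]$. The junction consists of three successive motions, each parametrized by $s\in[0,\ell]$:
\[
X+b(s)U,\qquad X+\frac s\ell(X'-X)+\ell U,\qquad X'+b(\ell-s)U .
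\]
Since $\int_0^\ell\dot b^2\le C\ell$, the velocities contribute at most $C\ell R^d$ to the cost.

We next bound the Fisher term. In the first and third motions, the law is a mixture of translates of the law of $(X,X^\out)$ or of $(X',X^\out)$. So the Fisher term does not exceed theirs. In the second motion, the law is obtained from that of $(X,X^\out)$ by a Markov kernel acting only on the inner variables. By the Cauchy--Schwarz inequality, the part of the Fisher term due to the outer variables does not increase. The part due to the inner variables is at most that of $\ell U$, hence at most $CR^d/\ell^2$.

The interaction between outer particles does not change. Consider a pair containing an inner particle $i$, when the noise has amplitude $b$. Averaging over $U_i$ bounds its interaction by $C/b$ if $b\le1$, and by $Cb^{-d}$ if $b\ge1$. The interaction vanishes unless the two particles are within $C(1+b)$ of each other in $(X,X^\out)$, or in $(X',X^\out)$ for the third motion. By \eqref{eq.pairs}, these pairs contribute at most
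\[
C\max(1,1/b)\;\E\big[\Pa(X)+\Pa(X')+\Pa(X^\out\cap2RQ)\big].
\]
The weighted sum of the last expectation over the good labellings is at most $CR^d$. For configurations made of Dirichlet ground states, this follows from Lemma~\ref{lem.superstable}. For the initial configuration, it follows from the same lemma applied to $\mu$, together with translation invariance.

Finally, $\int_0^\ell\max(1,1/b)\D s\le C\ell$. By \eqref{eq.rigid}, the excess energy at both ends of the junction is at most $\Ex(\mu_\omega)+CR^d$. Apart from the term $\Ex(\mu_\omega)$, a junction therefore costs at most $C\ell R^d$ on average. All the junctions together cost at most $C(k_0+1)\delta R^{d+1}\le C\tau R^{d+1}$.

\paragraph{Step 4: Proof of (a).} The total duration is $O(R)$. By \eqref{eq.background}, the terms $\Ex(\mu_\omega)$ contribute $o(R^{d+1})$, including in the phases where nothing moves. By Lemma~\ref{lem.entropy}, the final law $\nu$ satisfies
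\[
H(\nu|\mu)\le R^{d+1}\big(2\A(\rho,j)+C\tau+o(1)\big).
\]
In a good phase, each inner particle ends within $C\ell$ of $Ry_i(T)$, and no outer particle lies in $\frac12RQ$. So $\nu(\pi\in O)\to1$ if $\delta$ is small. We apply the entropy inequality
\[
\log\mu(A)\ge-\frac{H(\nu|\mu)+\log2}{\nu(A)}
\]
to $A=\{\pi\in O\}$, and let $\tau\to0$.

\paragraph{Step 5: Proof of (b).} Let $h$ be a vector of length $\operatorname{diam}\Omega'+1$. Let $B$ be a ball containing the $1$-neighbourhood of $\Omega'+[0,h]$, and choose $Q$ such that $B\subset\frac12Q$. We extend the process from $Y^{k_0}$ by moving the groups whose cube $Q_\alpha$ meets $\overline\Omega$. For small $\delta$ these cubes lie in $\Omega'$, so the groups contain at most $R^d(m(\Omega')+o(1))$ particles.

First add the noise $b(s)U_i$, $0\le s\le1$, to these particles. As in Step~3, this costs $O(R^d)$ on average. Then translate them by $Rh$ at constant speed in a time $\theta R$, where $\theta>0$. At the end, $R\Omega$ is empty in every good phase.

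During the translation, the Fisher term is at most that of $(Y^{k_0},X^\out)$. Average over the noise, and use \eqref{eq.pairs} and Lemma~\ref{lem.superstable}. For small $\tau$, the pairs containing a moving particle contribute at most
\[
C'\sum_{Q_\alpha\cap B\ne\emptyset}\Big\{E_D\big(n_\alpha^{k_0},(1-2C_1\tau)\ell\big)+n_\alpha^{k_0}\Big\}\le C'R^d\Big(1+\int F(m)\Big).
\]
Here we used $\rho+e(\rho)\le C'(1+F(\rho))$. The other pairs are unchanged. With \eqref{eq.rigid} and \eqref{eq.background}, the additional cost is at most
\[
C'R^{d+1}\Big\{\frac{m(\Omega')}\theta+\theta\Big(1+\int F(m)\Big)+o(1)\Big\}.
\]
We optimize in $\theta$ and conclude as in Step~4.
\end{proof}

\section{Proofs of the main results}\label{sec.concl}

\subsection{Proof of Theorem \ref{thm.ldp}}

By \eqref{eq.dual}, $I$ is convex and lower semicontinuous. Choosing $\varphi$ with $\varphi(0,\cdot)\geq\mathbf 1_B$, we see that the mass of any ball $B$ is bounded on the sublevel sets of $I$. These sets are therefore compact.

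The constant path gives $I(\rb\D x)=0$. Conversely, $p'(\lambda)=\rb$ by \eqref{eq.pure}, so $\B(\eps\varphi)=\eps\rb\int\varphi(0,\cdot)+o(\eps)$. If $I(m)=0$, then \eqref{eq.dual} gives $\int\varphi(0,\cdot)\D(m-\rb)\le0$ for all $\varphi\in\mathcal T$. Hence $m=\rb\D x$.

Proposition~\ref{prop.upper}, Chebyshev's inequality and \eqref{eq.dual} give the upper bound for compact sets, by the usual covering argument \cite[Theorem~4.5.3]{DZ}. Proposition~\ref{prop.upper} also provides constants $C_k$ such that $\E_\mu\exp(R^{d+1}\pi(B_k))\le\exp(C_kR^{d+1})$ along the whole sequence, where $B_k$ is the ball of radius $k$. The compact sets
\[
\{m:\ m(B_k)\le C_k+k+M\text{ for all }k\geq 1\},\qquad M>0,
\]
then show that the laws of $\pi$ are exponentially tight. So the upper bound holds for all closed sets.

The lower bound follows from Proposition~\ref{prop.lower}(a) and the second assertion of Proposition~\ref{prop.dual}. \qed

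\subsection{Proof of Theorem \ref{thm.hole}}

The set $\{m:m(\Omega)=0\}$ is closed and does not contain $\rb\D x$. Theorem~\ref{thm.ldp} thus gives the upper bound, and $S(\Omega)>0$. To see that $S(\Omega)$ is finite, take $|h|>\operatorname{diam}\Omega$ and the path
\[
\rho_t=\rb\big(1-\mathbf 1_\Omega+\mathbf 1_{\Omega+(1-t)h}\big),\qquad j_t=-\rb\,h\,\mathbf 1_{\Omega+(1-t)h}\qquad(0\le t\le1),
\]
continued by $(\rb,0)$. Dilating space and time by the same factor shows that $S(s\Omega)=s^{d+1}S(\Omega)$.

For the lower bound, fix $s>1$ and $m$ with $m(s\Omega)=0$ and $I(m)<\infty$. Choose an open set $\Omega'\supset\overline\Omega$ and a function $\zeta\in C_c^\infty(s\Omega)$ equal to $1$ on $\Omega'$. Let $(\rho^n,j^n)$ be given by Proposition~\ref{prop.dual}, and set
\[
M_n(t):=\int\zeta^2\rho^n_t,\qquad V_n(t):=1+\int F(\rho^n_t).
\]
Then $M_n(0)\to0$. By the continuity equation,
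\[
\Big|\frac{\mathrm d}{\mathrm dt}\sqrt{M_n}\Big|\le\|\nabla\zeta\|_\infty\Big(\int\frac{|j_t^n|^2}{\rho_t^n}\Big)^{1/2}.
\]
The actions are bounded, so Hardy's inequality gives $\int_{M_n(0)}^1M_n(t)\,t^{-2}\D t\le C$. We also have $\int_0^1V_n\le C$. By the Cauchy--Schwarz inequality,
\[
\int_{M_n(0)}^1\sqrt{M_nV_n}\,\frac{\mathrm dt}t\le C .
\]
Since $\int_{M_n(0)}^1\mathrm dt/t\to\infty$, there are times $t_n$ such that $M_n(t_n)V_n(t_n)\to0$. We apply Proposition~\ref{prop.lower}(b) to the part of $(\rho^n,j^n)$ after the time $t_n$, and let $n\to\infty$. This gives
\[
\liminf R^{-d-1}\log\mu\big(\pi(\Omega)=0\big)\ge-I(m).
\]
Optimizing in $m$ turns the right-hand side into $-s^{d+1}S(\Omega)$. It remains to let $s\to1$. \qed

\section{Small deviations and the equations of the optimal path}\label{sec.small}

Feynman \cite{Fey} and Reatto and Chester \cite{RC} argued that the long-wavelength fluctuations of the density in the ground state are Gaussian, with structure factor $|k|/(2c_s)$, where $c_s$ is the speed of sound. We recover this formula for large deviations of small amplitude. We do not prove the corresponding central limit theorem.

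\begin{Cor}
Assume that $F(\rb+r)=\frac{c_s^2}{2\rb}r^2+o(r^2)$ for some $c_s>0$. Then for all $f\in C_c^\infty(\R^d)$,
\[
\lim_{\eps\to0}\ \lim\ \frac1{\eps^2R^{d+1}}\log\E_\mu\exp\Big(\eps R^{d+1}\int f\D(\pi-\rb)\Big)=\frac{\rb}{4c_s}\int f\,\sqrt{-\Delta}\,f .
\]
\end{Cor}

\begin{proof}
The assumption implies \eqref{eq.pure}. By Varadhan's lemma \cite[Theorem~4.3.1]{DZ}, whose moment condition follows from Proposition~\ref{prop.upper}, the inner limit is $\eps^{-2}\Gamma(\eps f)$, with $\Gamma$ as in Section~\ref{sec.dual}. The quadratic parts of $\La$ and $\La^*$ at the origin are
\[
\La_2(r,j)=\frac{c_s^2r^2+|j|^2}{2\rb},\qquad\La_2^*(a,b)=\frac{\rb}2\Big(\frac{a^2}{c_s^2}+|b|^2\Big).
\]
Let $U=(r,j)\in\mathcal V$, and let $\varphi\in\mathcal T$ satisfy $2\varphi(0,\cdot)=f$. We use $\eps U$ in the definition of $\Gamma$, and $\eps\varphi$ in \eqref{eq.dual}. All limit points of $\eps^{-2}\Gamma(\eps f)$ then lie between
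\[
\int f\,r(0,\cdot)-2\int_0^\infty\!\!\int\La_2(U)\qquad\text{and}\qquad2\int_0^\infty\!\!\int\La_2^*(D\varphi).
\]
By Plancherel's formula, both expressions equal the announced value for
\[
\varphi=\tfrac12e^{-c_st\sqrt{-\Delta}}f,\qquad U=-\rb\,(c_s^{-2}\partial_t\varphi,\nabla\varphi).
\]
It remains to approximate this pair. The function $\varphi$ is $O(|(t,x)|^{-d})$ at infinity, so cutting it off far away changes $D\varphi$ arbitrarily little in $L^2$. The field $U$, extended by time reversal, is divergence-free in $L^2(\R^{1+d})$, hence an $L^2$ limit of elements of $\mathcal V$. The term $\int f\,r(0,\cdot)$ passes to the limit by the continuity equation.
\end{proof}

We end with a formal remark, which is not used above. If the optimizers in \eqref{eq.dual} are smooth, equality in Step~1 of the proof of Proposition~\ref{prop.dual} forces $j=-\rho\nabla\varphi$ and $e'(\rho)=\lambda-\partial_t\varphi+\frac12|\nabla\varphi|^2$ wherever $\rho>0$. The velocity $u=j/\rho$ then satisfies
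\[
\partial_t\rho+\Div(\rho u)=0,\qquad\partial_t(\rho u)+\Div(\rho u\otimes u)=\nabla\big(\rho e'(\rho)-e(\rho)\big).
\]
These are the Euler equations with the sign of the pressure reversed, which is the system solved in \cite{Aba,YK,YGK,AG}.

\end{document}
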